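\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}

\title{\textbf{Planted Clique Lower Bounds for Negative Spikes\\ and Sparse Phase Retrieval}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Negative correlation along an unknown $k$-sparse direction arises in principal component analysis, mixtures of linear regressions and phase retrieval. In each problem, known efficient methods need about $k$ times as many samples as exhaustive search. Brennan and Bresler (2020) derived these gaps from bipartite variants of the planted clique conjecture, but only for $k=o(n^{1/6})$, where $n$ is the sample size. This restriction forces the signal to be polynomially weak, and its removal was left open.

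We remove it by simulating a linear mediation model whose direct and indirect effects have opposite signs. The simulation turns a spiked Gaussian matrix into independent Gaussian samples with a spike of either sign, with exponentially small error. Under the ordinary planted clique conjecture, it shows that the computational threshold for a negative spike in dimension $d$ is $\min\{k,\sqrt d\}/\sqrt n$, up to logarithms, at every sparsity. Under the partite form of the conjecture and for $d\ge n$, it shows that sparse phase retrieval and mixed sparse regression need order $k^2$ samples even at an inverse polylogarithmic signal-to-noise ratio. We also derive the corresponding bound for robust sparse regression from the ordinary conjecture.
\end{abstract}

\section{Introduction}

Many sparse estimation problems can be solved with far fewer samples by exhaustive search than by any known polynomial-time method. Sparse PCA \cite{JL,BR}, sparse phase retrieval \cite{LV,CLM} and mixtures of sparse regressions \cite{FLWY} are standard examples. For a $k$-sparse signal, about $k$ samples suffice statistically, whereas efficient methods use about $k^2$. The strongest available evidence for such a gap is a reduction from a problem believed to be hard, usually planted clique. For a positive spike, tight reductions are known at every sparsity \cite{BB19}. They have been much harder to find when the data have \emph{less} variance in the hidden direction than in the others. This paper supplies them.

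Formally, let $\mathbb S_k$ be the set of unit vectors in $\R^d$ with at most $k$ nonzero entries. We observe $n$ independent samples whose law depends on an unknown $v\in\mathbb S_k$, and ask how weak the dependence can be before efficient detection fails.

\subsection{Negatively correlated models}

\begin{definition}[Negative-spike sparse PCA]\label{def:pca}
For $\theta\in(0,1)$, test $H_0:x_i\sim\cN(0,I_d)$ against $H_1:x_i\sim\cN(0,I_d-\theta vv^\top)$ for some $v\in\mathbb S_k$.
\end{definition}

\begin{definition}[Sparse regression without signs]\label{def:reg}
Let $x\sim\cN(0,I_d)$, $\eta\sim\cN(0,1)$ and a uniform sign $R$ be independent. In the \emph{mixture model} and in the \emph{model with even link $f$}, the response under $H_1$ is, respectively,
\[
y=R\,\tau\langle v,x\rangle+\eta,\qquad y=f(\tau\langle v,x\rangle)+\eta,\qquad v\in\mathbb S_k .
\]
Under $H_0$, $x$ and $y$ have the same marginal laws but are independent. Sparse phase retrieval is the case $f(u)=u^2$.
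\end{definition}

The two definitions are closely related. In the mixture model, $y$ is independent of $R$, and
\begin{equation}\label{eq:posterior}
x\mid(y,R)\sim\cN\Big(\frac{R\tau y}{1+\tau^2}\,v,\ I_d-\frac{\tau^2}{1+\tau^2}\,vv^\top\Big).
\end{equation}
A reduction to the regression problem thus has to produce a negative spike.

\subsection{Reductions for sparse models}

Berthet and Rigollet \cite{BR} gave the first reduction from planted clique to sparse PCA. Reductions to exactly Gaussian models followed in \cite{MW,GMZ,BBH18}, and Brennan and Bresler \cite{BB19} obtained tight bounds for the positively spiked covariance model. Bresler and Harbuzova \cite{BH} later reduced that model to the spiked Wigner model.

The closest work to ours is that of Brennan and Bresler \cite{BB20}. From bipartite variants of planted clique, they prove hardness for Definition~\ref{def:pca} when $\theta\ll k/\sqrt n$, and for the mixture model when $\tau^2\ll k/\sqrt n$, up to logarithms. They also treat robust sparse regression. These results assume
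\begin{equation}\label{eq:old}
k=o(n^{1/6})\qquad\text{and}\qquad k=o(\sqrt d).
\end{equation}
They regard the first condition as a limitation of their method and leave its removal open. Starting from their mixture bound, Lou, Bresler and Pananjady \cite{LBP} obtained hardness for smooth even links, including phase retrieval, where the gap had been conjectured by Cai, Li and Ma \cite{CLM}.

Condition \eqref{eq:old} matters. It confines $\theta$ and $\tau^2$ below $k^{-2}$, where more than $k^5$ samples are needed even without computational constraints. It therefore excludes the regime that motivates the conjecture, in which about $k$ samples suffice statistically. To our knowledge, the evidence in that regime has been limited to restricted classes of algorithms, such as statistical queries and low-degree polynomials \cite{FLWY,DKWB,AV}.

\subsection{Challenges in producing a negative spike}

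A positive spike is obtained by adding a random multiple of $v$ to independent noise, and the rows of a planted matrix already have this form. Adding an independent term can never lower a variance. The reduction of \cite{BB20} instead inverts a sample covariance matrix. In dimension $q$, their comparison of the inverse with a Wishart matrix needs $n\gg q^3$. Since planted clique needs $q\gg k^2$, this leads to $n\gg k^6$.

Our approach has a parallel in the work of Lahiry, Mukherjee and Sur \cite{LMS} on mediation analysis. There the covariance of a design depends on the unknown coefficient $\Theta$ of a mediator equation $M=B\Theta+E$. They bypass this dependence by splitting $M$ along the column space of $B$. The residual $P_B^\perp M=P_B^\perp E$ is Gaussian, free of $\Theta$, and independent of the least-squares estimate given $B$. Our simulation can be read as the same split in the opposite direction. Because the residual is free of $\Theta$, a noisy copy of $\Theta$ is enough to simulate the whole mediation model. The dependence of the covariance on $\Theta$, an obstacle in \cite{LMS}, is then exactly what a reduction needs.

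\subsection{Our Contributions}

\begin{enumerate}
\item We reduce the spiked Gaussian matrix model to the spiked covariance model with a spike of either sign (Theorem~\ref{thm:red}). The reduction preserves $v$ and assumes nothing about it.

\item We determine the computational threshold of negative-spike sparse PCA up to logarithms (Theorem~\ref{thm:pca}). Both conditions in \eqref{eq:old} are removed, and only the ordinary planted clique conjecture is used.

\item We prove the $k^2$ barrier for mixed sparse regression and sparse phase retrieval (Theorem~\ref{thm:reg}). The ordinary conjecture suffices for $k\le n^{1/4}$, which contains the range \eqref{eq:old}. For $d\ge n$, the partite conjecture gives every sparsity.

\item We obtain the lower bound of \cite{BB20} for robust sparse regression, for $d\ge n$, at every sparsity and from the ordinary conjecture (Theorem~\ref{thm:rob}).
\end{enumerate}

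\subsection{Outline of the paper}

Section~\ref{sec:setup} contains the assumptions and Section~\ref{sec:main} the results. Section~\ref{sec:outline} explains the arguments and credits the tools that we borrow. Section~\ref{sec:disc} lists the cases that remain open. The theorems are proved in Appendix~\ref{app:main}, using lemmas from Appendices~\ref{app:tech} and~\ref{app:aux}.

\subsection{Notations}

We write $\|\cdot\|$ for the Euclidean and operator norms, $\one_S$ for the indicator vector of $S$, and $\varphi$ for the standard normal density. The projection onto the column space of $B$ is $P_B$, and $P_B^\perp=I-P_B$. A \emph{standard Gaussian matrix} has independent $\cN(0,1)$ entries, and $Z,Z'$ always denote such matrices. A law is \emph{within $\delta$} of another if their total variation distance is at most $\delta$. The constant $C$ may change from line to line. Throughout,
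\[
\kappa:=\min\{k,\sqrt d,\sqrt n\}.
\]

\section{Preliminaries}\label{sec:setup}

\subsection{Setup and assumptions}

All parameters are indexed by $n$ and are given to the algorithms. As in \cite{BB19,BB20}, algorithms may use real arithmetic, standard matrix factorizations and Gaussian random numbers. A sequence of testing problems is \emph{hard} if, for all randomized polynomial-time tests, the type~I error plus the worst-case type~II error has limit inferior at least $1$.

\begin{assumption}\label{ass:dim}
We have $n\to\infty$, $k\to\infty$, $k\le d$ and $\log d\asymp\log n$.
\end{assumption}

Let $\mathcal G(N)$ be the random graph on $N$ vertices with edge probability $1/2$. To define $\mathcal G(N,K,r)$, split the vertices into $r$ known blocks of equal size, choose $K/r$ vertices uniformly from each block, and join all chosen vertices into a clique.

\begin{assumption}[Planted clique]\label{ass:pc}
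If $N\to\infty$ and $K=o(\sqrt N)$, testing $\mathcal G(N)$ against $\mathcal G(N,K,1)$ is hard.
\end{assumption}

\begin{assumption}[Partite planted clique]\label{ass:kpc}
If $N\to\infty$, $K=o(\sqrt N)$ and $K$ divides $N$, testing $\mathcal G(N)$ against $\mathcal G(N,K,K)$ is hard.
\end{assumption}

\begin{remark}
Assumption~\ref{ass:kpc} is the $k$-partite conjecture of \cite{BB20}, where it is supported by low-degree and statistical query bounds. We use it only in Theorem~\ref{thm:reg}(b). The reductions themselves are unconditional.
\end{remark}

We begin each reduction from planted clique with the following step, which is known in several forms \cite{MW,BBH18,BBH19}. Appendix~\ref{app:tech} proves the version stated here.

\begin{lemma}\label{lem:gauss}
Let $K=o(\sqrt N)$, let $r\in\{1,K\}$, and let $4r$ divide $N$. Put $\mu=1/(8\sqrt{\log N})$. There is a randomized polynomial-time map from graphs to $N\times N$ matrices that sends
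\[
\mathcal G(N/4)\ \text{ to within $o(1)$ of }\ Z,\qquad
\mathcal G(N/4,K,r)\ \text{ to within $o(1)$ of }\ \mu\one_S\one_S^\top+Z .
\]
Here $S$ is independent of $Z$ and consists of $K/r$ uniformly chosen elements from each of $r$ consecutive blocks of size $N/r$.
\end{lemma}

\section{Main Results}\label{sec:main}

\subsection{Lower bounds for the negative spike}

Suppose that we observe $W=\Theta+Z$, where $\Theta$ is either $0$ or $\lambda vv^\top$. Algorithm~\ref{alg} draws an exposure, uses $W$ to generate a mediator, and returns the outcome.

\begin{algorithm}[ht]
\caption{Synthetic mediation}\label{alg}
\begin{algorithmic}[1]
\Statex \textbf{Input:} $W\in\R^{q\times q}$, $\lambda>0$, and target spikes $s_1,\dots,s_n\ge-1/2$
\Statex \textbf{Exposure}
\State Draw independent standard Gaussian $n\times q$ matrices $\Gamma$ and $Z'$
\State $t_i\gets(\sqrt{1+2s_i}-1)/\lambda$ and $B\gets\mathrm{diag}(t_1,\dots,t_n)\,\Gamma$; if $\|B\|>1$, return $0$
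\Statex \textbf{Mediator}
\State $M\gets BW+(P_B-BB^\top)^{1/2}Z'+P_B^\perp Z'$
\Statex \textbf{Outcome}
\State \Return the rows $x_1,\dots,x_n$ of $(\Gamma+M)/\sqrt2$
\end{algorithmic}
\end{algorithm}

\subsubsection{The simulated mediator}

We will use the mediator step with several different designs.

\begin{lemma}\label{lem:med}
Fix $\Theta\in\R^{N\times q}$ and $B\in\R^{n\times N}$ with $\|B\|\le1$. Let $W=\Theta+Z$, and let $Z'\in\R^{n\times q}$ be independent of $Z$. Then
\begin{equation}\label{eq:med}
M:=BW+(P_B-BB^\top)^{1/2}Z'+P_B^\perp Z'
\end{equation}
satisfies $M=B\Theta+E$, where $E$ is a standard Gaussian matrix.
\end{lemma}

The law of $E$ does not depend on $(B,\Theta)$. Now let $B$ and $\Theta$ be functions of random variables that are independent of $(Z,Z')$. At a cost of $\Pp(\|B\|>1)$ in total variation, we may then treat $E$ as independent of all of those variables.

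\subsubsection{The reduction and its consequences}

\begin{theorem}\label{thm:red}
Let $v$ be any unit vector in $\R^q$, and suppose that
\[
\max_i|s_i|\le\min\Big\{\frac12,\ \frac{\lambda}{4(\sqrt n+\sqrt q)}\Big\}.
\]
If $W=Z$, the output of Algorithm~\ref{alg} is within $e^{-n/2}$ of $\cN(0,I_q)^{\otimes n}$. If $W=\lambda vv^\top+Z$, it is within $e^{-n/2}$ of $\bigotimes_{i=1}^n\cN(0,I_q+s_ivv^\top)$.
\end{theorem}

Spectral methods detect the input spike at $\lambda\asymp\sqrt q$ and the output spike at $|s_i|\asymp\sqrt{q/n}$. For $n\ge q$, the reduction therefore loses only a constant factor. Combining it with Lemma~\ref{lem:gauss} answers the question left open in \cite{BB20}.

\begin{theorem}\label{thm:pca}
Under Assumptions~\ref{ass:dim} and~\ref{ass:pc}, negative-spike sparse PCA is hard whenever
\[
\theta=o\bigg(\frac{\min\{k,\sqrt d,\sqrt n\}}{\sqrt{n\log n}}\bigg).
\]
If also $k=o(\sqrt{\min\{n,d\}})$, it remains hard when $v=\one_S/\sqrt k$ for a uniformly random $k$-set $S$.
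\end{theorem}

Two elementary tests match this bound. Under $H_1$, some coordinate has variance at most $1-\theta/k$, so the smallest diagonal entry of the sample covariance matrix detects $\theta\ge Ck\sqrt{\log d/n}$. Its smallest eigenvalue detects $\theta\ge C\sqrt{d/n}$. The threshold is thus $\min\{k,\sqrt d\}/\sqrt n$ up to logarithms. The term $\sqrt n$ in the minimum only excludes spikes of order $1/\sqrt{\log n}$ or larger. By comparison, exhaustive search detects $\theta\ge C\sqrt{k\log d/n}$.

\subsection{Lower bounds for sparse regression}

\subsubsection{Mixtures and phase retrieval}

We call a link $f:\R\to\R$ \emph{admissible} if it is fixed, even, and has an efficiently computable holomorphic extension to a neighborhood of $0$.

\begin{theorem}\label{thm:reg}
Let Assumption~\ref{ass:dim} hold, let $f$ be admissible, and suppose that
\[
\tau^2\le\frac{\kappa}{\sqrt n\,\log^6n}.
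\]
Both problems in Definition~\ref{def:reg} are hard in each of the following cases.
\begin{enumerate}
\item[(a)] Assumption~\ref{ass:pc} holds and $\kappa\le n^{1/4}$.
\item[(b)] Assumption~\ref{ass:kpc} holds and $d\ge\min\{n,\,2k\sqrt n\log n\}$.
\end{enumerate}
\end{theorem}

Up to logarithms, polynomial-time methods for the mixture model and for phase retrieval succeed with $k^2/\tau^4$ samples, and exhaustive search succeeds with $k/\tau^4$ \cite{CLM,FLWY}. Theorem~\ref{thm:reg} shows that the first rate cannot be improved. For example, take $d\ge n$, $k=\lceil\sqrt n\rceil$ and $\tau^2=\log^{-6}n$. Sparse phase retrieval is then hard with $n\approx k^2$ samples, although $k\,\mathrm{polylog}(k)$ samples suffice statistically.

\begin{remark}
These bounds also apply to estimation. Suppose that half of the sample efficiently yields a unit vector $\hat v$ with $\langle\hat v,v\rangle^2\ge1/2$, with probability at least $2/3$. On the other half, average $\psi_i(\langle\hat v,x_i\rangle^2-1)$, where $\psi_i$ is $-1$ for the negative spike, $y_i^2$ for the mixture and $y_i$ for phase retrieval. Given $\hat v$, this average has variance $O(1/n)$. Its mean is $0$ under $H_0$, and is $\theta\langle\hat v,v\rangle^2$ or $2\tau^2\langle\hat v,v\rangle^2$ under $H_1$. If $n\theta^2\to\infty$, respectively $n\tau^4\to\infty$, Chebyshev's inequality gives a test that contradicts hardness.
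\end{remark}

\subsubsection{Robust regression}

Let $P_\beta$ be the law of $(x,\langle\beta,x\rangle+\eta)$. In Huber's model, we observe $n$ independent samples from $(1-\epsilon)P_\beta+\epsilon Q$, where $Q$ is arbitrary.

\begin{theorem}\label{thm:rob}
Let Assumptions~\ref{ass:dim} and~\ref{ass:pc} hold. Suppose that $d\ge\min\{n,2k\sqrt n\log n\}$, that $n^{-1/2}\le\epsilon\le1/2$, and that
\[
\tau^2\le\frac{\epsilon\,\kappa}{\sqrt n\,\log^6n}.
\]
No polynomial-time estimator satisfies $\Pp(\|\hat\beta-\beta\|<\tau/2)\ge2/3$ for all large $n$, all $Q$, and all $k$-sparse $\beta$ with $\|\beta\|\le2\tau$.
\end{theorem}

For $\tau$ a large multiple of $\epsilon$, and $\epsilon$ at most inverse polylogarithmic, the theorem requires about $k^2/\epsilon^2$ samples. This matches the efficient estimators of \cite{BDLS} up to logarithms, whereas about $k/\epsilon^2$ samples suffice statistically \cite{Gao}.

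\section{Proof Outline}\label{sec:outline}

\subsection{Simulating a regression from its estimate}

In the mediator equation $M=B\Theta+E$, suppose that $B$ has full column rank. The decomposition used in \cite{LMS} is
\[
M=B\hat\Theta+P_B^\perp E,\qquad \hat\Theta=\Theta+(B^\top B)^{-1}B^\top E,
\]
and its two terms are independent given $B$. Each column of $\hat\Theta-\Theta$ has covariance $(B^\top B)^{-1}$, which dominates the identity when $\|B\|\le1$. Adding noise to $W=\Theta+Z$ therefore produces a copy of $\hat\Theta$. The first two terms of \eqref{eq:med} simulate the fitted values, and the last simulates the residual. This way of restoring white noise after a linear map also underlies the dense Bernoulli rotations of \cite{BB20}.

\subsection{Negative spikes from opposing effects}

The new step is to let the design enter the output a second time, as a direct effect. When $\Theta=\lambda vv^\top$, the rows produced by Algorithm~\ref{alg} obey
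\begin{equation}\label{eq:lsem}
M_i=t_i\lambda vv^\top\Gamma_i+E_i,\qquad \sqrt2\,x_i=\Gamma_i+M_i=(I+t_i\lambda vv^\top)\Gamma_i+E_i .
\end{equation}
The total effect of $\Gamma_i$ is the sum of a direct effect $I$ and an indirect effect $t_i\lambda vv^\top$. For $t_i<0$ these partly cancel along $v$, and in no other direction. The variance along $v$ then changes to first order in $t_i$, so we control its sign. The argument relies on having the same vector on both sides of $\Theta$. For this reason we start from a clique and not from a biclique.

\subsection{Proof highlights of the regression theorems}

Following \cite{BB20}, we draw the responses first and then generate the covariates from \eqref{eq:posterior}. This calls for a negative spike together with a hidden sign. For $\kappa\le n^{1/4}$, the mixture over the sign is close to a single Gaussian, and Theorem~\ref{thm:red} suffices. In general, we add a block-diagonal matrix of random signs to the design. The planted vertex in each block selects one sign per sample.

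Passing from the mixture to an even link by changing only the responses is an idea of \cite{LBP}. We give a short version based on adding imaginary noise, a device from the measurement error literature \cite{Ste}. Theorem~\ref{thm:rob} needs no negative spike. It uses Lemma~\ref{lem:med} with a sparse centered design, most of whose rows miss the clique.

\section{Discussion}\label{sec:disc}

The reductions above place negative spikes on the same footing as positive ones, for all signals that are at least polylogarithmically weak. Three cases remain open.

First, we do not obtain planted clique hardness at constant signal strength. In particular, we do not cover noiseless phase retrieval, or the spikes with $\theta$ close to $1$ that are used in \cite{KKMR,BDT} to study ill-conditioned sparse regression. The noise $E_i$ in \eqref{eq:lsem} keeps every variance at least $1/2$.

Second, Theorem~\ref{thm:reg} uses the partite conjecture when $\kappa>n^{1/4}$. We do not know how to generate the hidden signs from an ordinary planted clique.

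Third, Theorem~\ref{thm:reg}(b) and Theorem~\ref{thm:rob} require $d\ge n$ or $d\gtrsim k\sqrt n\log n$. For robust regression in smaller dimensions, the bound of \cite{BB20} under \eqref{eq:old} is not superseded.

\appendix

\section{Proofs of Main Theorems}\label{app:main}

To prove hardness, it suffices to give a polynomial-time map that sends the null graph to within $o(1)$ of $H_0$, and the planted graph to within $o(1)$ of a mixture of laws in $H_1$. All our graphs have at least a constant multiple of $\min\{n,d\}$ vertices. By Assumption~\ref{ass:dim}, time polynomial in $(n,d)$ is then polynomial in the size of the graph.

Total variation distance cannot increase under a randomized map, so we may replace the output of Lemma~\ref{lem:gauss} by its ideal law. Samples in $\R^q$ with $q\le d$ are extended to $\R^d$ by appending independent $\cN(0,1)$ coordinates. Inequalities are asserted for all large $n$.

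\subsection{Proofs for the negative spike}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Since $|\sqrt{1+2s}-1|=2|s|/(1+\sqrt{1+2s})\le2|s|$, we have $|t_i|\le1/(2\sqrt n+2\sqrt q)$. Lemma~\ref{lem:norm}(i) gives
\[
\Pp(\|B\|>1)\le\Pp(\|\Gamma\|>2\sqrt n+2\sqrt q)\le e^{-n/2}.
\]
At this cost, Lemma~\ref{lem:med} lets us write $M=B\Theta+E$, with $E$ standard Gaussian and independent of $\Gamma$.

If $\Theta=0$, the output $(\Gamma+E)/\sqrt2$ is a standard Gaussian matrix. If $\Theta=\lambda vv^\top$, then \eqref{eq:lsem} holds. The rows are independent centered Gaussian vectors with covariance matrices
\[
\tfrac12\big\{(I+t_i\lambda vv^\top)^2+I\big\}=I+\tfrac12\big\{(1+t_i\lambda)^2-1\big\}vv^\top=I+s_ivv^\top.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:spikes}
Let Assumption~\ref{ass:dim} hold, let $\bar s=o(\kappa/\sqrt{n\log n})$, and put $N=4\lfloor\min\{n,d\}/4\rfloor$. There are $K=o(\sqrt N)$ and a polynomial-time map with the following property, uniformly over inputs $s_1,\dots,s_n\in[-\bar s,\bar s]$. It sends $\mathcal G(N/4)$ to within $o(1)$ of $\cN(0,I_d)^{\otimes n}$. It sends $\mathcal G(N/4,K,1)$ to within $o(1)$ of a mixture of the laws $\bigotimes_i\cN(0,I_d+s_ivv^\top)$, where the mixing law on $v\in\mathbb S_k$ does not depend on the $s_i$.
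\end{proposition}

\begin{proof}
Take $K=1+\lfloor64\bar s\sqrt{n\log n}\rfloor$. Since $\kappa\to\infty$, we have $K=o(\kappa)$. Hence $K\le k$ and $K=o(\sqrt N)$. Lemma~\ref{lem:gauss} with $r=1$ produces $Z$ or $\lambda vv^\top+Z$, where $v=\one_S/\sqrt K$ and
\[
\lambda=\mu K\ge8\bar s\sqrt n\ge4\bar s(\sqrt n+\sqrt N).
\]
Also $\bar s\to0$. Apply Theorem~\ref{thm:red} with $q=N$, and extend the samples to $\R^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pca}]
Apply Proposition~\ref{prop:spikes} with $s_i=-\theta$. If $k=o(\sqrt{\min\{n,d\}})$, its proof also works with $K=k$, because increasing $K$ only increases $\lambda$. A uniform permutation of the $d$ coordinates then makes the support of $v$ uniform.
\end{proof}

\subsection{Proofs for mixtures and phase retrieval}

We first prove that the mixture model is hard under the weaker condition
\begin{equation}\label{eq:weak}
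\tau^2=o\big(\kappa/(\sqrt n\log^4n)\big).
\end{equation}
In both cases (a) and (b), draw $y_1,\dots,y_n$ independently from $\cN(0,1+\tau^2)$ and put
\[
a_i=\frac{\tau y_i}{1+\tau^2},\qquad\theta=\frac{\tau^2}{1+\tau^2}.
\]
With probability at least $1-2n^{-3}$, we have $\max_ia_i^2\le16\tau^2\log n$. We condition on responses for which this holds. By \eqref{eq:posterior}, it suffices to produce independent vectors $x_i$ with law $\cN(0,I_d)$ in the null case, and with law
\begin{equation}\label{eq:target}
\tfrac12\cN(a_iv,I_d-\theta vv^\top)+\tfrac12\cN(-a_iv,I_d-\theta vv^\top)
\end{equation}
in the planted case, where $v\in\mathbb S_k$ is independent of the responses.

\subsubsection{The mixture model in case (a)}

Apply Proposition~\ref{prop:spikes} with $s_i=a_i^2-\theta$ and $\bar s=16\tau^2\log n$, which is allowed by \eqref{eq:weak}. The null case is immediate.

In the planted case, \eqref{eq:target} and $\cN(0,I_d+s_ivv^\top)$ have the same independent component orthogonal to $v$. After division by $\sqrt{1+s_i}$, their components along $v$ are the two laws in Lemma~\ref{lem:chi}, with $u=a_i^2/(1+s_i)\le2\bar s$. The $\chi^2$ divergence between the two product laws is therefore at most $\exp(Cn\bar s^4)-1$. By \eqref{eq:weak} and $\kappa\le n^{1/4}$, we have $n\bar s^4=o(\kappa^4/n)=o(1)$. Hence the product laws are within $o(1)$ of each other.

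\subsubsection{The mixture model in case (b)}

Set
\[
K=\lfloor\sqrt n/\log n\rfloor,\quad m=4\lfloor n/(4K)\rfloor,\quad N=Km,\quad k'=\min\{k,K\},\quad q=k'm .
\]
Then $n/2\le N\le n$ and $K=o(\sqrt N)$. Moreover,
\[
\sqrt n\le m\le2\sqrt n\log n,\qquad k'\ge\kappa/(2\log n),\qquad q\le\min\{n,2k\sqrt n\log n\}\le d .
\]
Apply Lemma~\ref{lem:gauss} with $r=K$ and keep the first $q$ columns. This gives $W=\Theta+Z\in\R^{N\times q}$. In the null case $\Theta=0$. In the planted case,
\[
\Theta=\mu\sqrt{k'}\,\one_Sv^\top,\qquad v=\one_{S'}/\sqrt{k'},\qquad S'=S\cap\{1,\dots,q\},
\]
and $|S'|=k'$, because $S$ has one element in each block.

Assign to each $i\le n$ one of the $K$ blocks, denoted $b(i)$, using each block at most $\lceil n/K\rceil\le3m$ times. Draw a standard Gaussian $n\times q$ matrix $\Gamma$ and independent uniform signs $R_{ij}$. Define the $n\times N$ design
\[
B=(t\Gamma,\,0)+D,\qquad t=\frac{\sqrt{1-2\theta}-1}{\mu k'},\qquad
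D_{ij}=\frac{\sqrt2\,a_iR_{ij}}{\mu\sqrt{k'}}\,\one\{j\in b(i)\}.
\]
After its rows are reordered, $D$ is block diagonal, with $K$ blocks of size at most $3m\times m$. We apply Lemma~\ref{lem:norm}(i) to $\Gamma$, and Lemma~\ref{lem:norm}(ii) to the signs in each block. With probability at least $1-e^{-n/2}-2Ke^{-m}$,
\[
\|t\Gamma\|\le\frac{C\tau^2\sqrt n}{\mu k'}\le\frac{C\tau^2\sqrt n\log^{3/2}n}{\kappa},\qquad
\|D\|^2\le\frac{C\tau^2m\log n}{\mu^2k'}\le\frac{C\tau^2\sqrt n\log^4n}{\kappa}.
\]
Both bounds are $o(1)$ by \eqref{eq:weak}, so $\Pp(\|B\|>1)=o(1)$.

Form $M$ by \eqref{eq:med} and output the rows of $(\Gamma+M)/\sqrt2$. By Lemma~\ref{lem:med}, we may take $M=B\Theta+E$, with $E$ independent of $S$, $\Gamma$ and the signs. In the null case the output is standard Gaussian. In the planted case, let $j(i)$ be the element of $S$ in block $b(i)$. Then
\[
x_i=a_iR_{i,j(i)}\,v+\frac{(I+t\mu k'vv^\top)\Gamma_i+E_i}{\sqrt2}.
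\]
Given $S$, the signs $R_{i,j(i)}$ are independent and uniform, and they are independent of $(\Gamma,E)$. Since $(1+t\mu k')^2=1-2\theta$, the second term has law $\cN(0,I-\theta vv^\top)$. The $x_i$ are therefore independent with the laws \eqref{eq:target}.

\subsubsection{Even links}

\begin{lemma}\label{lem:link}
For every admissible $f$ there is $c_f>0$ with the following property. Put $\rho=c_f(\log n)^{-3/4}$ and suppose that $\tau\le\rho$. A polynomial-time map, acting on the responses only, sends $n$ samples from the mixture model with parameter $\tau/\rho$ to within $o(1)$ of $n$ samples from the model with link $f$ and parameter $\tau$. This holds under $H_0$, and under $H_1$ uniformly in $v$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
The assumed bound on $\tau$ implies \eqref{eq:weak}, so the mixture model is hard. It also gives $(\tau/\rho)^2\le C\kappa/(\sqrt n\log^{9/2}n)$. Thus $\tau\le\rho$, and $\tau/\rho$ satisfies \eqref{eq:weak} as well. Lemma~\ref{lem:link} transfers hardness to the link $f$.
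\end{proof}

\subsection{Proofs for robust regression}

\begin{proof}[Proof of Theorem~\ref{thm:rob}]
Set
\[
N=4\lfloor n/4\rfloor,\quad K=\lfloor\sqrt n/\log n\rfloor,\quad k'=\min\{k,K\},\quad q=\lfloor Nk'/(2K)\rfloor .
\]
Then $k'\ge\kappa/(2\log n)$ and $q\le d$. Apply Lemma~\ref{lem:gauss} with $r=1$ and keep the first $q$ columns. In the planted case, $\Theta=\mu\one_S\one_{S'}^\top$ with $S'=S\cap\{1,\dots,q\}$. The hypergeometric variable $|S'|$ has mean $k'/2+O(1)$ and variance at most $k'/2$. Since $k'\to\infty$, we have $k'/4\le|S'|\le k'$ with probability $1-o(1)$. Fix such an $S$.

Put $\sigma^2=1+4\tau^2$ and $p=\epsilon/(2K)$. Draw $y_i\sim\cN(0,\sigma^2)$ and $\xi_{ij}\sim\mathrm{Bernoulli}(p)$, all independent, and define the $n\times N$ design
\[
B_{ij}=\frac{4\tau y_i}{\sigma^2\mu\epsilon\sqrt{k'}}\,(p-\xi_{ij}).
\]
We have $\frac12\log n\le pn\le\epsilon\sqrt n\log n$. By Lemma~\ref{lem:norm}(iii), the matrix $(p-\xi_{ij})$ has norm at most $C\sqrt{pn\log n}$ with probability $1-o(1)$. With the same probability, $\max_iy_i^2\le16\log n$. On these events,
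\[
\|B\|^2\le\frac{C\tau^2\log n}{\mu^2\epsilon^2k'}\,pn\log n\le\frac{C\tau^2\sqrt n\log^5n}{\epsilon\kappa}=o(1).
\]
Let $x_i$ be the $i$th row of the matrix $M$ in \eqref{eq:med}. By Lemma~\ref{lem:med}, up to $o(1)$ in total variation, the pairs $(x_i,y_i)$ are independent and identically distributed given $S$. In the planted case, $x_i=\mu(B\one_S)_i\one_{S'}+E_i$.

The event that $\xi_{ij}=0$ for all $j\in S$ is independent of $(y_i,E_i)$. Its probability is $(1-p)^K\ge1-\epsilon/2$. On this event,
\[
x_i=y_i\beta/\sigma^2+E_i,\qquad\beta:=2\tau\one_{S'}/\sqrt{k'},\qquad\tau\le\|\beta\|\le2\tau .
\]
Conditionally on the event, $(x_i,y_i)$ is centered Gaussian with covariance $\Sigma_1$, while $P_\beta$ has covariance $\Sigma_0$, where
\[
\Sigma_1=\begin{pmatrix}I+\beta\beta^\top/\sigma^2&\beta\\ \beta^\top&\sigma^2\end{pmatrix}\succeq
\Sigma_0=\begin{pmatrix}I&\beta\\ \beta^\top&1+\|\beta\|^2\end{pmatrix}.
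\]
The determinants are $\sigma^2$ and $1$. Hence the density of $\cN(0,\Sigma_1)$ is everywhere at least $\sigma^{-1}$ times that of $P_\beta$. Since $\sigma^{-1}\ge1-2\tau^2\ge1-\epsilon/2$, the law of $(x_i,y_i)$ dominates $(1-\epsilon)P_\beta$. It therefore has the form $(1-\epsilon)P_\beta+\epsilon Q$.

In the null case $x_i=E_i$, and the same comparison applies with $\beta=0$. Given an estimator as in the theorem, declare that a clique is present when $\|\hat\beta\|\ge\tau/2$. The two errors of this test sum to at most $2/3+o(1)$, which contradicts Assumption~\ref{ass:pc}.
\end{proof}

\section{Proofs of the technical lemmas}\label{app:tech}

\begin{proof}[Proof of Lemma~\ref{lem:gauss}]
\emph{Filling the diagonal.} Let $m=N/r$, so that $m\ge\sqrt N$. Mark each of $N$ vertices independently with probability $1/2$. Except with probability $re^{-m/8}=o(1)$, every block has at least $m/4$ marked vertices. Embed each block of the input graph, by a uniform injection, into the marked vertices of the corresponding block. Copy the edges and non-edges of the input, fill all other pairs with fair bits, and put the marks on the diagonal. In the null case, the resulting symmetric array is within $o(1)$ of one with independent fair bits on and above the diagonal.

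In the planted case, compare with the ideal array. There $S$ is drawn first, all entries in $S\times S$ equal $1$, and the remaining entries on and above the diagonal are fair bits. In both arrays, given the marks, $S$ is uniform among the sets having $K/r$ marked vertices in each block. The off-diagonal entries also have the same law given $S$ and the marks. Only the laws of the marks differ, and their $\chi^2$ divergence is
\[
\E\,2^{|S\cap\tilde S|}-1\le(1+K/N)^K-1=o(1),
\]
where $\tilde S$ is an independent copy of $S$. For $r=K$, the overlap is $\mathrm{Binomial}(K,K/N)$. For $r=1$, it is hypergeometric, and expectations of convex functions are bounded by their binomial counterparts \cite[Theorem~4]{Hoe}.

\emph{Making the entries Gaussian.} Put $\nu=\sqrt2\mu$, $\ell(x)=e^{\nu x-\nu^2/2}$ and $\bar\ell=\min\{\ell,2\}$. Then
\[
\delta:=1-\int\bar\ell\varphi\le\Pp\Big(\cN(0,1)>\frac{\log2}{\nu}-\frac\nu2\Big)\le N^{-4}.
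\]
Replace a bit $1$ by a draw from $\bar\ell\varphi/(1-\delta)$, and a bit $0$ by a draw from $(2-\bar\ell)\varphi/(1+\delta)$. Rejection sampling does this with exponentially small failure probability in $N$ attempts. The first density and $\ell\varphi$ both dominate $\bar\ell\varphi$, so a bit $1$ is sent to within $\delta$ of $\cN(\nu,1)$. The average of the two densities dominates $\varphi/(1+\delta)$, so a fair bit is sent to within $\delta$ of $\cN(0,1)$. The total error is at most $N^2\delta+o(1)=o(1)$.

\emph{Removing the symmetry.} Call the resulting symmetric array $V$. Draw independent $U_{ij}\sim\cN(0,1)$ for $i\le j$, and set $U_{ji}=-U_{ij}$ for $i<j$. Under the ideal law and given $S$, the entries of $(V+U)/\sqrt2$ are jointly Gaussian and uncorrelated. They have unit variance, and their mean is $\mu$ on $S\times S$ and $0$ elsewhere.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:med}]
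Since $\|B\|\le1$, the matrix $P_B-BB^\top$ is positive semidefinite, and its range lies in the column space of $B$. We have
\[
E=BZ+\big\{(P_B-BB^\top)^{1/2}+P_B^\perp\big\}Z' .
\]
The columns of $E$ are independent centered Gaussian vectors with covariance $BB^\top+(P_B-BB^\top)+P_B^\perp=I_n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:link}]
After shifting the response, we may assume that $f(0)=0$. As $f$ is even, $|f(\zeta)|\le C|\zeta|^2$ near $0$. Put $L=1+4\sqrt{\log n}$. Choose $c_f$ so that $f$ is holomorphic near the disc $\mathcal D=\{|\zeta|\le2\rho L\}$ and satisfies $|f|\le1/(4L)$ on it. For $\zeta\in\mathcal D$, define
\[
h_\zeta(y)=\operatorname{Re}\varphi\big(y-f(\zeta)\big)=\varphi(y)\operatorname{Re}e^{yf(\zeta)-f(\zeta)^2/2}.
\]
For $|y|\le L$, the exponent has modulus at most $1/3$. Hence $\varphi/2\le h_\zeta\le3\varphi/2$ on $[-L,L]$. For complex $c$, we have $\int\varphi(y-c)\,dy=1$ and $|\varphi(y-c)|=\varphi(y-\operatorname{Re}c)\,e^{(\operatorname{Im}c)^2/2}$. It follows that
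\[
\Big|\int_{-L}^Lh_\zeta-1\Big|\le4n^{-8}.
\]

Given a response $y_0$ from the mixture model, draw $w\sim\cN(0,1)$ and set $\zeta=\rho(y_0+iw)$. If $\zeta\in\mathcal D$, output a draw from the density proportional to $h_\zeta$ on $[-L,L]$. Rejection sampling does this in polynomial time, with exponentially small failure probability. If $\zeta\notin\mathcal D$, output $0$.

Under $H_1$, write $g=\langle v,x\rangle$, so that $\zeta=R\tau g+\rho(\eta+iw)$. Condition on $(x,R)$ with $|g|\le L$, an event of probability at least $1-2n^{-8}$. The event $\mathcal E=\{|\eta+iw|\le L\}$ has probability at least $1-n^{-8}$. Given $\mathcal E$, the law of $\zeta$ is invariant under rotations about $R\tau g$, and it is supported on a disc contained in $\mathcal D$. The mean value property of holomorphic functions and the evenness of $f$ give
\[
\E[h_\zeta(y)\mid x,R,\mathcal E]=\varphi\big(y-f(R\tau g)\big)=\varphi\big(y-f(\tau g)\big).
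\]
On $[-L,L]$, the conditional density of the output is thus at least $(1-5n^{-8})\,\varphi(y-f(\tau g))$. The target law $\cN(f(\tau g),1)$ gives mass at least $1-2n^{-8}$ to this interval. Each sample is therefore within $O(n^{-8})$ of its target.

Under $H_0$, the input response is independent of $x$ and has the same marginal law as under $H_1$. Both properties pass to the output, so the same bound applies. Summing over the $n$ samples completes the proof.
\end{proof}

\section{Auxiliary lemmas}\label{app:aux}

The three bounds in the next lemma are \cite[Theorem~II.13]{DS}, \cite[Theorem~4.4.5]{Ver}, and a special case of \cite[Theorem~1.6]{Tro}.

\begin{lemma}\label{lem:norm}
Let $A$ be an $a\times b$ matrix with independent entries, and let $u>0$.
\begin{enumerate}
\item[(i)] If the entries are standard normal, then $\Pp(\|A\|>\sqrt a+\sqrt b+u)\le e^{-u^2/2}$.
\item[(ii)] If they are uniform signs, then $\Pp(\|A\|>C(\sqrt a+\sqrt b+u))\le2e^{-u^2}$.
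\item[(iii)] If they are centered, bounded by $1$ in absolute value and of variance at most $p$, and if $a,b\le n$, then $\Pp(\|A\|\ge u)\le2n\exp\{-u^2/(2pn+2u/3)\}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:chi}
For $0\le u\le1/2$, let $P=\frac12\cN(\sqrt u,1-u)+\frac12\cN(-\sqrt u,1-u)$. Then $\chi^2(P\,\|\,\cN(0,1))\le Cu^4$.
\end{lemma}

\begin{proof}
For $\sigma=\pm1$, let $p_\sigma$ be the density of $\cN(\sigma\sqrt u,1-u)$. Completing the square gives
\[
\int\frac{p_\sigma p_{\sigma'}}{\varphi}=\frac1{\sqrt{1-u^2}}\exp\Big(\frac{\sigma\sigma'u-u^2}{1-u^2}\Big).
\]
Averaging over the two signs, we obtain
\[
1+\chi^2=\frac{e^{u/(1+u)}+e^{-u/(1-u)}}{2\sqrt{1-u^2}}.
\]
The numerator is even in $u$ and equals $2-u^2+O(u^4)$. The denominator is also $2-u^2+O(u^4)$. Hence $\chi^2=O(u^4)$, uniformly on $[0,1/2]$.
\end{proof}

\end{document}
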